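\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Oc}{\mathcal O}
\newcommand{\hf}{\mathfrak h}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ub}{\bar u}
\theoremstyle{definition}
\newtheorem{mainthm}{Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Dynamical mean-field equations of a dense fluid]{Long time derivation of the dynamical mean-field equations of a dense fluid in high dimension}
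\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the dynamical mean-field equations of Maimbourg, Kurchan and Zamponi, in their nonequilibrium form, from Newton's laws for a dense fluid in dimension $d\to\infty$. The particles interact through a smooth repulsive potential of finite range, and start from a Poisson configuration with Maxwellian velocities. The derivation holds for every value of the rescaled density and on every finite time interval. We also prove that the limiting equations have a unique global solution.

Like Deng, Hani and Ma, we use time layers: we propagate through them an ansatz which remembers the history back to time zero, and whose coefficients come from the limiting equation. The main difficulty is that each particle has superpolynomially many possible partners, so the forces have no useful Lipschitz bound. We overcome it with a modulated energy that contains a virial term.
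\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The rigorous kinetic theory of Newtonian particles with short-range forces is a theory of dilute gases. Collisions are isolated events, and recollisions are errors to be removed. Under these conditions Lanford \cite{Lan} derived the Boltzmann equation for short times, and Deng, Hani and Ma \cite{DHM} for the whole regular lifespan of its solution.

In a liquid, each particle touches many others at all times and meets the same partners repeatedly. No closed equation is known in fixed dimension. However, Maimbourg, Kurchan and Zamponi \cite{MKZ} predicted in 2016 that the dynamics closes exactly as the dimension tends to infinity. Their equations, extended out of equilibrium in \cite{AMZ}, are the dynamical counterpart of the mean-field theory of glasses \cite{PUZ}. The existing derivations are formal.

In this paper we prove the prediction for Newtonian dynamics started from an uncorrelated configuration, for arbitrary rescaled density and arbitrarily long times.

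\subsection{Setup and the main result}

\subsubsection{The particle system} Fix $\varphi>0$, $\theta\geq0$ and $V\in C^4(\Rb)$. We assume that $V'\leq0$, that $V=0$ on $[0,\infty)$, and that the first four derivatives of $V$ are bounded. The \textbf{gap} between two points of $\Rb^d$ is
\[g(x,y)=\tfrac d2\big(|x-y|^2-1\big).\]

\begin{definition}[The dense fluid]\label{def.fluid}
Let $L_d\to\infty$ be arbitrary. Let $(X_i)$ be a Poisson process on $(\Rb/L_d\mathbb Z)^d$, whose intensity $\rho$ is such that a unit ball contains $\varphi d$ points on average. Let $v_i$ be independent $N(0,\theta I_d)$ vectors. We extend the configuration periodically to $\Rb^d$, and set $x_i(t)=X_i+u_i(t)/d$, where
\begin{equation}\label{newton}
\ddot u_i=-\sum_{j\neq i}V'(h_{ij})(x_i-x_j),\qquad h_{ij}=g(x_i,x_j),\qquad u_i(0)=0,\quad \dot u_i(0)=v_i.
\end{equation}
We write $\Pb^0,\Eb^0$ for the law seen from a typical particle. Thus $\Eb^0F_0=(\rho L_d^d)^{-1}\Eb\sum_iF_i$, with the sum over one period. Under $\Pb^0$ the configuration is the Poisson process with an extra particle $0$ at the origin.
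\end{definition}

Equation \eqref{newton} is Newton's law for particles of mass $d^2$ with pair potential $V(g(x,y))$. It conserves $\frac12\sum|\dot u_i|^2+\sum_{i<j}V(h_{ij})$ and has a global solution. The packing fraction is $\varphi d\,2^{-d}$, and a particle has of order $d$ simultaneous contacts. This is the scaling of \cite{MKZ,AMZ}.

\subsubsection{The limiting equations} They couple a scalar process $U$, which describes one coordinate of a displacement, to a scalar process $\hf$, which describes one gap.

\begin{definition}[The dynamical mean-field equations]\label{def.dmft}
Let $\kappa(t)$, $M(t,s)$ and $\Gamma(t,s)$ be continuous, with $\Gamma$ positive semidefinite.
\begin{enumerate}
\item \emph{One particle.} Let $\xi$ be a centered Gaussian process with covariance $\Gamma$, and let $v\sim N(0,\theta)$ be independent of it. Define
\begin{equation}\label{one}
\ddot U(t)=\xi(t)-\kappa(t)U(t)+\int_0^tM(t,s)U(s)\dd s,\qquad U(0)=0,\quad \dot U(0)=v.
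\end{equation}
Put $\Cc(t,s)=\Eb\, U(t)U(s)$. Let $R(\cdot,s)$ vanish for $t\leq s$, and solve \eqref{one} with $\xi=0$ for $t>s$, with $\partial_tR(s^+,s)=1$.
\item \emph{Two particles.} Let $Y$ be a centered Gaussian process with covariance $2\Cc$. Given an initial gap $g\in\Rb$, define
\begin{align}
\hf(t)&=g+Y(t)+\Cc(t,t)-2\int_0^tR(t,s)V'(\hf(s))\dd s,\label{two}\\
S(t,s)&=R(t,s)-2\int_s^tR(t,r)V''(\hf(r))S(r,s)\dd r.\label{resp}
\end{align}
\item \emph{Self-consistency.} Put $\av{F}=\varphi\int_\Rb e^g\,\Eb F\dd g$. We call $(\kappa,M,\Gamma)$ a \textbf{solution} if
\begin{equation}\label{sc}
\begin{gathered}
\kappa(t)=\av{V''(\hf(t))+V'(\hf(t))},\qquad \Gamma(t,s)=\av{V'(\hf(t))V'(\hf(s))},\\
M(t,s)=2\av{V''(\hf(t))S(t,s)V''(\hf(s))}.
\end{gathered}
\end{equation}
\end{enumerate}
\end{definition}

These are the equations of \cite{AMZ} without friction or thermal noise, for uncorrelated initial positions, up to normalization. We have written the equation for the gap in integral form.

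\subsubsection{The main result}

\begin{mainthm}\label{main}
Let $V,\varphi,\theta$ be as above. The equations of Definition \ref{def.dmft} have exactly one solution on $[0,\infty)$. For every $T<\infty$, the following limits hold in $L^1(\Pb^0)$ as $d\to\infty$.
\begin{enumerate}
\item If $\Phi$ is bounded and Lipschitz on $C[0,T]$, and $s,t\leq T$, then
\[\frac1d\sum_{\alpha=1}^d\Phi(u_{0,\alpha})\to\Eb\,\Phi(U),\qquad \frac{u_0(t)\cdot u_0(s)}d\to\Cc(t,s),\qquad\frac{|\dot u_0(t)|^2}d\to\Eb\,\dot U(t)^2.\]
\item If $\Psi$ is bounded and Lipschitz on $C[0,T]$, and $\Psi(h)=0$ whenever $h(0)$ exceeds some constant $g_*$, then
\[\frac1d\sum_{j\neq0}\Psi(h_{0j})\to\av{\Psi(\hf)}.\]
\end{enumerate}
\end{mainthm}

\begin{remark} We comment on the hypotheses.
\begin{enumerate}
\item \emph{No smallness.} The parameters $\varphi$, $\theta$, $T$ and the size of $V$ are arbitrary, and $V$ need not be convex.
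\item \emph{The system.} The dynamics is deterministic and takes place in Euclidean space. There are no random shifts and no fixed lists of neighbors. The box may grow arbitrarily fast with $d$.
\item \emph{What is not proved.} We do not treat hard cores, unbounded or attractive forces, or Gibbs initial data. In particular, the theorem makes no assertion about the equilibrium glass transition. We obtain no rate in $d$.
\end{enumerate}
\end{remark}

\subsection{Background and history}

\subsubsection{Dilute gases} The theorem of \cite{DHM} is surveyed in \cite{BGSS}. It has been extended to short-range potentials in \cite{OAI} and \cite{DJW}. In all these works a typical particle undergoes a bounded number of isolated collisions, and the limit is Markovian. In Theorem \ref{main}, repeated interactions of the same pair survive in the limit and produce the memory terms.

\subsubsection{Liquids in high dimension} The equations were obtained in \cite{MKZ} from a virial expansion for trajectories. Cavity derivations were given in \cite{Sza,AMZ,LBRS}. Poisson initial data were used in \cite{MZ} to study jamming. We know of no earlier proof for a fluid of mutually interacting particles, even for short times or small $\varphi$.

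\subsubsection{Rigorous dynamical mean-field theory} Such equations have been justified for spin glasses \cite{BG,BDG} and for gradient methods with random data \cite{CCM,GTMKZ}. There, one vector evolves in a fixed dense disorder. The works \cite{CCM,GTMKZ} are the closest to ours in technique. They discretize time and rely on the Gaussian conditioning of Bolthausen \cite{Bol} and Bayati--Montanari \cite{BM}. We use the same conditioning, but the Lipschitz stability available in those models is missing here.

\subsection{Main ideas of the proof}

\subsubsection{Time layers and the ansatz} The central idea of \cite{DHM} is to avoid expanding the full solution over a long interval. Time is cut into layers. The one-particle part is replaced by the solution of the limiting equation, and only the correlations are followed back to time zero. This is done for a truncated dynamics, and histories with cycles are shown to be rare.

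We borrow the time layers, which here serve as a time discretization. We truncate the interaction to pairs with initial gap at most $H$, and use layers of length $\tau$. On each layer, the ansatz for a particle is the mean-field process $U$. Its correlation with each neighbor is an explicit memory term reaching back to time zero. Each cycle costs a factor $e^{-cd}$, so the diagrammatic expansion and cutting algorithm of \cite{DHM} are not needed.

\subsubsection{Ungluing the tree} On a tree, the space attached to each particle can be rotated separately. The two ends of each bond then carry independent directions, and Gaussian conditioning applies at all particles at once.

\subsubsection{Removing the truncation} A displacement $u_i$ of the natural size $\sqrt d$ can change a gap by $\sqrt d$. Hence a particle has $e^{c\sqrt d}$ possible partners, and we cannot assume that the true dynamics avoids the unforeseen ones. We use a modulated energy in the spirit of \cite{Daf,Bre}, to which we add a virial term. A repulsive force at an unforeseen contact pushes the particles back toward the ansatz, and the virial term records this with a favorable sign. Particles which stray far from the ansatz are controlled by a crowding estimate that is uniform in their position.

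\subsection{Parameters and notations} We let $d\to\infty$ first, and then $\tau\to0$, $H\to\infty$. The symbols $o(\cdot)$, $o_\Pb(\cdot)$ and $O_\Pb(\cdot)$ refer to $d\to\infty$ with $\tau,H$ fixed. The constants $C,C_0,C_*,\Lambda$ may depend on $V,\varphi,\theta,T,\Psi$ and on the bound $\Theta$ in \eqref{kin}, but \emph{not} on $d,\tau,H$. The constants $c,D,K$ may depend on $\tau,H$ as well.

We write $a_{ij}=X_i-X_j$ and $g_{ij}=g(X_i,X_j)$. For fixed $x$, the gaps $g(X_i,x)$ of the points within distance $L_d/2$ of $x$ form a Poisson process with intensity
\begin{equation}\label{int}
\varphi d\,(1+2g/d)^{d/2-1}\leq e\varphi d\,e^{g},\qquad g>-d/2.
\end{equation}
We use the Mecke formula and the identity $\Eb e^{\sum F(X_i)}=\exp\big(\rho\int(e^F-1)\big)$; see \cite{LP}. We also use the symmetry $\Eb^0\sum_jF_{0j}=\Eb^0\sum_jF_{j0}$.

\section{The layered equations}\label{sec.layer}

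Let $0\leq\tau\leq1$ and $1\leq H\leq\infty$. Put $t_k=k\tau$, and let $\fl t$ be the largest $t_k\leq t$. If $\tau=0$, put $\fl t=t$.

\begin{definition}\label{def.layer}
The \textbf{layered equations} are those of Definition \ref{def.dmft} with two changes. First, $\av\cdot$ is integrated only over $g\leq H$. Second, times are rounded as follows:
\begin{align*}
\ddot U(t)&=\xi(\fl t)-\kappa(\fl t)U(\fl t)+\int_0^{\fl t}M(\fl t,s)U(\fl s)\dd s,\\
\hf(t)&=g+Y(t)+\Cc(t,t)-2\int_0^tR(t,s)V'(\hf(\fl s))\dd s,\\
S(t,s)&=R(t,s)-2\int_s^tR(t,r)V''(\hf(\fl r))S(\fl r,s)\dd r,\\
M(t,s)&=2\av{V''(\hf(t))S(t,s)V''(\hf(\fl s))}.
\end{align*}
Here $R$ is the response function of the first equation, and $R,S$ vanish for $t\leq s$.
\end{definition}

For $\tau>0$ and $H<\infty$ these equations are solved recursively, one layer at a time, for all $t\geq0$. In all cases
\begin{equation}\label{duh}
U(t)=R(t,0)v+\int_0^tR(t,s)\xi(\fl s)\dd s.
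\end{equation}
Moreover, the derivative of $\hf(t)$ with respect to $Y$, in the direction of a path $z$, is
\begin{equation}\label{der}
z(t)-2\int_0^tS(t,s)V''(\hf(\fl s))z(\fl s)\dd s.
\end{equation}
Until Section \ref{sec.reduce} removes it, we work on an interval $[0,T']\subseteq[0,T]$ under the assumption
\begin{equation}\label{kin}
\Eb\,\dot U(t)^2\leq\Theta\qquad(t\leq T').
\end{equation}

\begin{lemma}\label{lem.apriori}
Under \eqref{kin}, the quantities $\kappa,M,\Gamma,R,\partial_tR,S,\partial_tS$ and $\Eb\,\ddot U^2$ are bounded by $C$. The kernels $\kappa,M,\Gamma$ are $C$-Lipschitz in $t$.
\end{lemma}
\begin{proof}
Let $Y^*=\sup|Y|\leq\int|\dot Y|$. By Jensen's inequality and \eqref{kin}, $\Eb e^{4Y^*}\leq C$. If $g>Y^*$, the positive function $g+Y(t)+\Cc(t,t)$ solves the equation for $\hf$. Thus
\begin{equation}\label{touch}
\text{all derivatives of $V$ vanish along $\hf$ unless }g\leq Y^*,\qquad\av{\one_{g\leq Y^*}}\leq\varphi\,\Eb e^{Y^*}\leq C.
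\end{equation}
This bounds $\kappa$ and $\Gamma$.

Let $r(x)$ and $p(x)$ be the suprema of $|R(t,s)|$ and $|S(t,s)|$ over $t-s\leq x$ and over all realizations. By \eqref{touch}, $|M(t,s)|\leq Cp(t-s)$. With $\iota(x)=x$, the equations give
\[r\leq\iota+C\iota*(r+p*r),\qquad p\leq r+Cr*p.\]
Put $\hat r=\int_0^{X}e^{-\lambda x}r(x)\dd x$, and define $\hat p$ likewise. Then
\[\hat r\leq\lambda^{-2}(1+C\hat r+C\hat p\hat r),\qquad \hat p\leq\hat r+C\hat r\hat p.\]
For a large constant $\lambda$, continuity in $X$ gives $\hat r\leq2\lambda^{-2}$ and $\hat p\leq4\lambda^{-2}$ up to $X=T'$. So $r$ and $p$ are bounded in $L^1$, and the same inequalities bound them uniformly.

The other bounds now follow from the equations. The Lipschitz property follows from \eqref{touch} and $|\dot\hf|\leq|\dot Y|+C$.
\end{proof}

\begin{lemma}\label{lem.stab}
Consider two solutions satisfying \eqref{kin}, with parameters $(\tau,H)$ and $(\tau',H')$. Then their functions $\kappa,M,\Gamma,\Cc,R,\partial_tR$ differ on $[0,T']$ by at most $C\eta$, where $\eta=\tau+\tau'+e^{-H}+e^{-H'}$.
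\end{lemma}
\begin{proof}
Let $\Delta_1(t)$ be the largest difference of $(\Cc,R,\partial_tR)$ at times up to $t$. Let $\Delta_2(t)$ be the same for $(\kappa,M,\Gamma)$. By Lemma \ref{lem.apriori}, removing the rounding from the equation for $R$ creates an error at most $C\eta$. Gronwall's inequality and \eqref{duh} then give
\[\Delta_1(t)\leq C\eta+C\int_0^t\Delta_2(s)\dd s.\]

Each of $\kappa,M,\Gamma$ has the form $\av{F(Y)}$, with $F$ bounded and supported in $\{g\leq Y^*\}$. We change the ingredients one at a time. Removing the rounding costs $C\eta$, because $|\dot\hf|\leq|\dot Y|+C$. Removing the cutoff costs $C\Eb(e^{Y^*}-e^H)_+\leq C\eta$. Changing $R$ and the drift $\Cc(t,t)$ costs $C\Delta_1(t)$, by Gronwall's inequality for \eqref{two}--\eqref{resp}.

It remains to change the law of $Y$. Differentiating \eqref{two}--\eqref{resp} twice shows that $D^2F(Y)$ is a measure on $[0,t]^2$ of total variation at most $C\one_{g\leq Y^*}$. Here we use $V\in C^4$. Take independent processes $Y,Y'$ with the two laws, and put $Y_\sigma=\sqrt\sigma Y+\sqrt{1-\sigma}Y'$. Gaussian integration by parts gives
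\[|\partial_\sigma\av{F(Y_\sigma)}|\leq C\Delta_1(t)\av{\one_{g\leq Y_\sigma^*}}\leq C\Delta_1(t).\]
Hence $\Delta_2\leq C\Delta_1+C\eta$, and Gronwall's inequality concludes the proof.
\end{proof}

\section{Statement of the main estimate}\label{sec.reduce}

\begin{proposition}\label{prop.main}
Let $\tau>0$ and $\max(1,g_*)\leq H<\infty$. Assume that the layered solution satisfies \eqref{kin}. On an enlarged probability space there are curves $\ub_i$ with $\ub_i(0)=0$ and $|\ub_i|+|\dot\ub_i|\leq\Lambda\sqrt d$, such that:
\begin{enumerate}
\item With probability $1-o(1)$, $\ub_0$ equals a process whose coordinates are independent copies of the layered process $U$.
\item We have $\sup_{t\leq T'}\Eb^0|\dot u_0-\dot\ub_0|^2\leq Cd(\tau^2+e^{-H})+o(d)$.
\item If $T'=T$, then $\Eb^0\big|d^{-1}\sum_j\Psi(h_{0j})-\av{\Psi(\hf)}\big|\leq C(\tau^2+e^{-H})^{1/2}+o(1)$, where $\hf$ is the layered process.
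\end{enumerate}
\end{proposition}

We prove this in Sections \ref{sec.ansatz}--\ref{sec.energy}.

\begin{proof}[Proof of Theorem \ref{main} assuming Proposition \ref{prop.main}]
By conservation of energy, $V\geq0$ and \eqref{int},
\[d^{-1}\Eb^0|\dot u_0(t)|^2\leq\Theta_0:=\theta+e\varphi\int e^gV(g)\dd g.\]
Put $\Theta=(\sqrt{\Theta_0}+1)^2$, and let $T'\leq T$ be maximal such that \eqref{kin} holds. Parts (1) and (2) of the proposition give
\[(\Eb\,\dot U(T')^2)^{1/2}\leq\sqrt{\Theta_0}+C(\tau^2+e^{-H})^{1/2}.\]
By continuity, $T'=T$ once $\tau$ and $e^{-H}$ are small.

By Lemma \ref{lem.stab}, the layered solutions converge uniformly on $[0,T]$ as $\tau\to0$ and $H\to\infty$. The estimates in its proof show that the limit solves the equations of Definition \ref{def.dmft}. Any two solutions satisfy \eqref{kin} for some $\Theta$, so Lemma \ref{lem.stab} with $\eta=0$ gives uniqueness.

The layered processes $U$ and $Y$ are tight in $C[0,T]$ by \eqref{kin}, and their covariances converge. Hence $U$, $Y$ and, for each $g$, $\hf$ converge in law. By \eqref{duh}, $\Eb\,\dot U(t)^2$ converges too. All the assertions now follow from the proposition and the law of large numbers, by letting $d\to\infty$ and then $\tau\to0$, $H\to\infty$.
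\end{proof}

\section{Construction of the ansatz}\label{sec.ansatz}

From now on $\tau,H,T'$ are fixed, times belong to $[0,T']$, and all mean-field objects are the layered ones.

\subsection{Cycles are rare} Write $i\sim j$ if $g_{ij}\leq H$, that is, if $|a_{ij}|\leq r_H:=(1+2H/d)^{1/2}$. Put $r_*=1+2d^{-1/20}$.

In the \textbf{branching model}, the children of the origin form a Poisson process of intensity $\rho$ in $B(0,r_*)$. The children of every other vertex form an independent Poisson process of intensity $\rho$ in the ball of radius $r_H$ around it. Children of the origin outside $B(0,r_H)$ are called \textbf{distant}. They are not joined to the origin in the graph $\sim$.

\begin{lemma}\label{lem.tree}
Fix $J\in\mathbb N$ and $\eta>0$. There is a coupling under which the following hold with $\Pb^0$-probability at least $1-e^{-cd}$. The points of $B(0,r_*)$, together with their neighborhoods in the graph $\sim$, agree with the branching model up to generation $J$. In these generations all degrees in $\sim$ are at most $Dd$, with $D=D(H,\varphi)$. The vectors joining parents to children have length at least $0.99$, and their pairwise inner products are at most $\eta$ in absolute value.
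\end{lemma}
\begin{proof}
We may take $\eta$ small. Except with probability $e^{-cd}$, the first $J+1$ generations have $\exp(O(d^{19/20}))$ vertices. Each degree, length or inner product violates the stated bound with probability at most $e^{-cd}$. So all the bounds hold with the required probability.

On this event, two vertices that are not parent and child are at distance at least $1.3$. Now explore the true process one ball at a time. This differs from the branching model only if a ball meets an earlier point other than the parent of its center, or a new child falls in a previously explored ball. The distance bound excludes both.
\end{proof}

\subsection{The layer-by-layer construction} We first fix a realization of the scalar processes. Put
\[p^0=v,\qquad p^{k+1}=\ddot U(t_k),\qquad f^k=-V'(\hf(t_k))\qquad(t_k\leq T').\]
Apply the Gram--Schmidt procedure to $(p^k)$ for the inner product $\Eb$, and to $(f^k)$ for the inner product $\av\cdot$. Call the results $(e^k)$ and $(q^k)$, where a term is zero if it brings no new direction. Write
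\[U(t)=\sum_lc_l(t)e^l,\qquad f^k=\sum_{l\leq k}\beta_{kl}q^l.\]
With independent standard normals $\zeta^l,\gamma^l,\gamma'^l$, we realize
\[\xi(t_k)=\sum_{l\leq k}\beta_{kl}\zeta^l,\qquad Y=y+y',\qquad y(t)=\sum_lc_l(t)\gamma^l,\quad y'(t)=\sum_lc_l(t)\gamma'^l.\]
These have the required covariances. The variable $e^k$ is a linear function of $(v,\zeta^0,\dots,\zeta^{k-1})$. The variable $q^k$ is a bounded function of $g$ and of $\gamma^l+\gamma'^l$, $l\leq k$.

We now produce such variables from the configuration. Give each particle independent standard Gaussian vectors $\tilde\zeta_i^k\in\Rb^d$. Give each ordered pair $i\sim j$ independent standard normals $\tilde\gamma_{ij}^k$, and a length $\ell_{ij}$ distributed as the norm of $N(0,I_d/d)$. Let $A_i$ be the matrix with rows $\ell_{ij}a_{ij}/|a_{ij}|$, $j\sim i$.

\begin{definition}\label{def.ansatz}
We define $e_i^k,\zeta_i^k\in\Rb^d$, and vectors $q_i^k,\gamma_i^k$ indexed by $j\sim i$, in the order $e^0,\gamma^0,q^0,\zeta^0,e^1,\dots$, simultaneously for all $i$.
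\begin{enumerate}
\item The vector $e_i^k$ is the scalar formula for $e^k$, applied to $(v_i,\zeta_i^0,\dots,\zeta_i^{k-1})$. The entry $q_{ij}^k$ is the scalar formula for $q^k$, applied to $g_{ij}$ and $\gamma_{ij}^l+\gamma_{ji}^l$.
\item Let $P_i^k$ and $\Pi_i^k$ be the orthogonal projections on the spans of $e_i^0,\dots,e_i^k$ and of $q_i^0,\dots,q_i^k$. Let $\hat e_i^k$ and $\hat q_i^k$ be the unit vectors along $(1-P_i^{k-1})e_i^k$ and $(1-\Pi_i^{k-1})q_i^k$. Set
\begin{equation}\label{innov}
\gamma_i^k=\sqrt d\,(1-\Pi_i^{k-1})A_i\hat e_i^k+\Pi_i^{k-1}\tilde\gamma_i^k,\qquad
\zeta_i^k=\sqrt d\,(1-P_i^k)A_i^{\mathsf T}\hat q_i^k+P_i^k\tilde\zeta_i^k.
\end{equation}
If the unit vector is undefined, use $\tilde\gamma_i^k$ or $\tilde\zeta_i^k$ instead.
\item Put $U_i(t)=\sum_lc_l(t)e_i^l$ and $y_{ij}(t)=\sum_lc_l(t)\gamma_{ij}^l$. Let $\hf_{ij}$ solve the layered gap equation with $g=g_{ij}$ and $Y=y_{ij}+y_{ji}$. Put $f_{ij}=-V'(\hf_{ij})$.
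\end{enumerate}
\end{definition}

Note that $U_i(0)=0$ and $\dot U_i(0)=v_i$. All outputs at $i$ depend only on the marked ball of some fixed graph radius $K\geq2$ around $i$. The construction commutes with rotations. We measure its error on the bond $ij$ by
\[\epsilon_{ij}=\sup_t\sum_{m=0}^1\Big|\partial_t^m\Big(a_{ij}\cdot U_i(t)-y_{ij}(t)-\int_0^tR(t,s)f_{ij}(\fl s)\dd s\Big)\Big|.\]

\subsection{Ungluing} Consider the component of the origin in the branching model. Its \textbf{unglued version} has the same tree and the same gaps, but the directions $n_{ij}=a_{ij}/|a_{ij}|$ of all \emph{ordered} adjacent pairs are independent and uniform. Definition \ref{def.ansatz} makes sense there, and the $A_i$ are independent matrices with independent $N(0,1/d)$ entries.

To return to the branching model, put $O_0=I$. For each child $j$ of $i$, choose $O_j$ uniformly among the orthogonal maps with $O_jn_{ji}=-O_in_{ij}$. Apply $O_i$ to all the vectors in $\Rb^d$ attached to $i$. By rotation invariance, the result has the law of the branching model. This replaces $U_i$ by $O_iU_i$ and leaves all scalar outputs unchanged. In particular:
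\begin{itemize}
\item[$(\ast)$] Given the unglued data, the components of the curves $U_j$, $j\sim0$, orthogonal to $a_{0j}$ are rotated by independent uniform rotations of $a_{0j}^\perp$.
\end{itemize}

\begin{lemma}\label{lem.cond}
In the unglued model, the entries of all $\gamma_i^k$ and $\zeta_i^k$ are independent standard normals, independent of the tree, the gaps and the $v_i$. The $\gamma_{j0}^k$, $j\sim0$, are also independent of $A_0$. Moreover $\sum_{j\sim0}\epsilon_{0j}^2=o_\Pb(d)$, and
\begin{equation}\label{acc}
\Big|\ddot U_0(t_k)-\sum_{j\sim0}f_{0j}(t_k)a_{0j}-\av{f^k}U_0(t_k)\Big|=o_\Pb(\sqrt d).
\end{equation}
\end{lemma}
\begin{proof}
\textbf{Proof part 1: independence.} Before computing $\gamma^k$, reveal the tree, the gaps, the velocities, the Gaussian marks already used, and all $A_iP_i^{k-1}$ and $\Pi_i^{k-1}A_i$. Each earlier step observed a linear image of $A_i$, chosen as a function of the past. So, by induction, the matrices $(1-\Pi_i^{k-1})A_i(1-P_i^{k-1})$ are conditionally independent, and have the laws they would have for fresh Gaussian matrices. This is the conditioning argument of \cite{Bol,BM}.

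The vectors $\hat e_i^k$ are known at this stage. Hence \eqref{innov} defines independent standard Gaussian vectors $\gamma_i^k$, independent of the past. The same reasoning applies to $\zeta^k$. If $A_0$ is revealed at the start, nothing changes at the particles $i\neq0$.

\textbf{Proof part 2: the action of $A_0$.} Drop the index $0$, and write $x\approx y$ if $|x-y|=o_\Pb(\sqrt d)$. Omit the indices for which the scalar $e^k$ or $q^k$ is zero. By Part 1, the $d$ coordinates at the origin are independent copies of the one-particle variables. The data on its bonds are also independent and identically distributed, and by \eqref{int} their sums divided by $d$ converge to $\av\cdot$. Thus $e^k\approx\sqrt d\,\hat e^k$ and $q^k\approx\sqrt d\,\hat q^k$. Also $\|A\|=O_\Pb(1)$.

For $l<k$, the vector $\hat e^k$ is orthogonal to the range of $P^l$. So \eqref{innov} gives $\sqrt d\,A^{\mathsf T}\hat q^l\cdot\hat e^k=\zeta^l\cdot\hat e^k$, and
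\[\sqrt d\,A\hat e^k=\gamma^k-\Pi^{k-1}\tilde\gamma^k+\sum_{l<k}(\zeta^l\cdot\hat e^k)\hat q^l.\]
The second term is $O_\Pb(1)$. The law of large numbers, and the same computation for $A^{\mathsf T}$, give
\[Ae^k\approx\gamma^k+\sum_l\Eb[\zeta^le^k]\,q^l,\qquad A^{\mathsf T}q^k\approx\zeta^k+\sum_l\av{\gamma^lq^k}\,e^l.\]
Here the coefficients are computed from the scalar variables, and vanish for $l\geq k$ and $l>k$ respectively.

\textbf{Proof part 3: the memory terms.} By linearity and \eqref{duh}, the first relation gives
\[AU(t)\approx y(t)+\int_0^tR(t,s)f(\fl s)\dd s,\]
together with its time derivative. The errors are bounded combinations of finitely many vectors. For the second relation, integrate by parts in $\gamma^l$ and use \eqref{der}:
\[A^{\mathsf T}f(t_k)\approx\xi(t_k)-\av{V''(\hf(t_k))}U(t_k)+\int_0^{t_k}M(t_k,s)U(\fl s)\dd s=\ddot U(t_k)-\av{f^k}U(t_k).\]
Finally $\max_j\big||a_{0j}|/\ell_{0j}-1\big|\to0$ in probability, so the rows of $A$ may be replaced by the $a_{0j}$.
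\end{proof}

\subsection{Regular particles} We return to the true configuration. Call $i$ \textbf{regular} if the following hold.
\begin{enumerate}
\item The vertices at graph distance less than $K$ from $i$ have degree at most $Dd$, and $|a_{ij}|\geq0.99$ for $j\sim i$.
\item For all $t$, we have $|U_i|+|\dot U_i|+|\ddot U_i|\leq\Lambda\sqrt d$ and $\big||U_i(t)|^2/d-\Cc(t,t)\big|\leq\varepsilon_d$.
\item We have $\sum_{j\sim i}\epsilon_{ij}^2\leq\varepsilon_dd$.
\end{enumerate}
By Lemmas \ref{lem.apriori}, \ref{lem.tree} and \ref{lem.cond}, we can choose $\Lambda$ and $\varepsilon_d\to0$ such that $\Pb^0(0\text{ is regular})\to1$. Regularity depends only on the ball of graph radius $K$, and is unaffected by the rotations $O_i$.

\textbf{The ansatz} is $\ub_i=U_i$ for regular $i$, and $\ub_i=0$ otherwise. This proves Proposition \ref{prop.main}(1). For irregular $i$ we reset $\epsilon_{ij}=0$, so that
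\begin{equation}\label{eps}
\Eb^0\sum_{j\sim0}(\epsilon_{0j}^2+\epsilon_{j0}^2)=o(d).
\end{equation}
Put $\bar x_i=X_i+\ub_i/d$, $\bar b_{ij}=\bar x_i-\bar x_j$ and $\bar h_{ij}=g(\bar x_i,\bar x_j)$. Then
\begin{equation}\label{gap}
\bar h_{ij}=g_{ij}+a_{ij}\cdot\ub_i+a_{ji}\cdot\ub_j+|\ub_i-\ub_j|^2/(2d).
\end{equation}

\begin{lemma}\label{lem.cons}
Under $\Pb^0$, we have $\sum_{j\sim0}\min\big(1,\sup_t|\bar h_{0j}-\hf_{0j}|\big)=o_\Pb(d)$. At each time $t_k$,
\[\Big|\ddot\ub_0+\sum_{j\sim0}V'(\bar h_{0j})\bar b_{0j}\Big|=o_\Pb(\sqrt d).\]
\end{lemma}
\begin{proof}
By symmetry and Cauchy--Schwarz, the origin has $o(d)$ irregular neighbors on average. When $0$ and $j$ are regular, \eqref{gap} gives
\[|\bar h_{0j}-\hf_{0j}|\leq\epsilon_{0j}+\epsilon_{j0}+\varepsilon_d+|\ub_0\cdot\ub_j|/d.\]
Split $\ub_j$ into its parts orthogonal and parallel to $a_{0j}$. By $(\ast)$, the first contributes $O(\sqrt d)$ to the conditional mean of $\sup_t|\ub_0\cdot\ub_j|$. The second contributes at most $\Lambda\sqrt d\sup_t|n_{0j}\cdot\ub_0|$, and $\sum_j\sup_t|n_{0j}\cdot\ub_0|^2=O_\Pb(d)$ because $\|A_0\|=O_\Pb(1)$. With \eqref{eps}, this proves the first claim.

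Next, $|\sum_jf_{0j}\ub_j|=O_\Pb(d)$. Indeed, the orthogonal parts are conditionally independent and centered, and the parallel parts are controlled by $\|A_0\|$. Since $d^{-1}\sum_jf_{0j}(t_k)\to\av{f^k}$, \eqref{acc} gives
\[\Big|\ddot\ub_0-\sum_jf_{0j}\bar b_{0j}\Big|=o_\Pb(\sqrt d).\]
The matrix with rows $\bar b_{0j}$, $j\sim0$, has norm $O_\Pb(1)$. So the first claim lets us replace $f_{0j}$ by $-V'(\bar h_{0j})$.
\end{proof}

\section{Geometric estimates}\label{sec.geom}

For $x\in\Rb^d$, define the \textbf{reach} of $i$ toward $x$ by
\[Z_i(x)=\sup_t\big(|(X_i-x)\cdot\ub_i(t)|+|(X_i-x)\cdot\dot\ub_i(t)|\big),\qquad Z_{ij}=Z_i(X_j)+Z_j(X_i).\]
The function $Z_i$ vanishes at $X_i$ and is $\Lambda\sqrt d$-Lipschitz. We need two further facts.

First, suppose that the law of $\ub_i$ is invariant under rotations, and $|X_i-x|\leq2$. Then
\begin{equation}\label{subg}
\Eb\exp(Z_i(x)^2/C)\leq2.
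\end{equation}
To see this, put $z=X_i-x$ and bound $Z_i(x)$ by $C(|z\cdot\dot\ub_i(0)|+\int|z\cdot\ddot\ub_i|)$. Then use Jensen's inequality and the Gaussian tail of a coordinate on the sphere. The same proof applies to the orthogonal parts in $(\ast)$.

Second, put $y_{ij}^*=\sup_t(|y_{ij}|+|\dot y_{ij}|)$. By Lemma \ref{lem.apriori},
\begin{equation}\label{near}
Z_i(X_j)\leq y_{ij}^*+C+\epsilon_{ij}\qquad(j\sim i).
\end{equation}
In the branching model, $y^*_{ij}$ also satisfies \eqref{subg}, since $\Eb\,\ddot U^2\leq C$.

\begin{definition}[Good particles]\label{def.good}
Put $C_0=4(\Lambda+2)^2+|g_*|$ and $\Oc_i=\{j\sim i:g_{ij}\leq C_0+Z_{ij}\}$.

A regular particle is \textbf{tidy} if its ball of graph radius $2K+1$ is a tree, whose edge vectors have length at least $0.99$ and pairwise inner products at most $\eta$ in absolute value. Here $\eta=\eta(K)$ is small. Put
\[Q^*(x)=\sum_{i\text{ tidy}}\big(C_0+Z_i(x)-g(X_i,x)\big)_+.\]
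A tidy particle $i$ is \textbf{good} if it satisfies the following, and every other particle is \textbf{bad}.
\begin{itemize}
\item[(G1)] $\sum_{j\in\Oc_i}(1+Z_{ij})^2\leq C_*d$, and the matrix with rows $a_{ij}$, $j\in\Oc_i$, has norm at most $C_*$.
\item[(G2)] $Q^*(x)\leq d^{1.9}$ whenever $|x-X_i|\leq2$.
\end{itemize}
Let $Q(x)$ be the sum defining $Q^*(x)$, restricted to good particles.
\end{definition}

A term of $Q^*(x)$ vanishes unless $|X_i-x|\leq1+Cd^{-1/2}$. So (G2) implies
\begin{equation}\label{crude}
Q(x)\leq d^{1.9}\qquad\text{for every }x\in\Rb^d.
\end{equation}

\begin{proposition}\label{prop.geom}
For a suitable $C_*$, the following hold.
\begin{enumerate}
\item $\Pb^0(0\text{ is bad})\to0$.
\item $\Eb^0\sum_{j:\,g_{0j}>H}(C_0+Z_{0j}-g_{0j})_+\leq Cde^{-H}+o(1)$.
\item There are random variables $w_j\geq0$ with $\Eb^0w_0=o(d)$, such that
\[Q(X_j+z/d)\leq C(d+|z|^2)+w_j\qquad\text{for all }z\in\Rb^d.\]
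\end{enumerate}
\end{proposition}
\begin{proof}
The origin is tidy with probability $1-o(1)$, by Lemma \ref{lem.tree}. We divide the rest into 4 parts.

\textbf{Proof part 1: condition (G1).} On bonds with $\epsilon_{0j}+\epsilon_{j0}\leq1$, use \eqref{near} and the law of large numbers. Their contribution to $d^{-1}\sum_{\Oc_0}(1+Z_{0j})^2$ is at most
\[C\av{(1+y^*+y'^*)^2\,\one_{g\leq C+y^*+y'^*}}+o_\Pb(1)\leq C+o_\Pb(1).\]
By \eqref{eps} there are $o_\Pb(d)$ other bonds. They contribute $o_\Pb(1)$, by \eqref{eps}, \eqref{near} and uniform integrability of $(y^*)^2$.

For a unit vector $z$, set
\[N(z)=\sum_{j\sim0}\big(d\,(a_{0j}\cdot z)^2/20-2(g_{0j})_+\big)_+.\]
By \eqref{int}, $\log\Eb^0e^{N(z)}\leq Cd\int e^{g-2g_+}\dd g\leq Cd$. Hence, with probability $1-o(1)$, we have $N(z)\leq Cd$ on a $\frac12$-net of the sphere with at most $5^d$ points. On this event, for \emph{every} set $\Oc$ of neighbors, the matrix with rows $a_{0j}$, $j\in\Oc$, has squared norm at most $C+Cd^{-1}\sum_{\Oc}(g_{0j})_+$. For $\Oc=\Oc_0$ we have $g_{0j}\leq C_0+Z_{0j}$, and (G1) follows.

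\textbf{Proof part 2: condition (G2).} We work under the Poisson law $\Pb$. Fix $x$, and say that $i$ \emph{reaches} $x$ if $g(X_i,x)<C_0+1+Z_i(x)$. Then $|X_i-x|\leq1.05$. Call two particles \emph{linked} if their graph distance is at most $2K+1$.

We first bound the tidy particles adjacent to some particle $o$ with $|X_o-x|\leq0.4$. If one exists, then $o$ is the only particle within $0.4$ of $x$, since a second one would create an edge shorter than $0.99$. So there are at most $Dd$ such tidy particles. Let $\mathcal S$ be the set of the other tidy particles reaching $x$.

We claim that each $i\in\mathcal S$ is linked to at most $n_0=n_0(K)$ members of $\mathcal S$. Otherwise, consider the subtree of bounded depth spanned by $i$ and these members. Some vertex $o$ has at least $n_1$ children in it, where $n_1\to\infty$ with $n_0$. This gives $n_1$ members of $\mathcal S$ joined to $o$ by edge-disjoint paths of lengths $l_s\geq1$. The mean of the vectors $X_s-X_o$ has squared norm at most $C(K/n_1+K^2\eta)$. Averaging $|X_s-x|^2\leq1.05^2$, we obtain, for $n_1$ large and $\eta$ small,
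\[0.98\,\mathrm{mean}(l_s)+|X_o-x|^2\leq1.12.\]
So $|X_o-x|<0.4$ and some $l_s=1$. This contradicts the definition of $\mathcal S$.

Next let $m=\lceil d^{1.1}\rceil$. We bound the expected number of ordered $m$-tuples of pairwise unlinked regular particles reaching $x$. Apply the Mecke formula to all the vertices of their $m$ balls of graph radius $K$. The resulting density is a product of intensities times the void probability $\exp(-\rho|\bigcup_aW_a|)$. Here $W_a$ is the union of the Euclidean balls of radius $r_H$ around the vertices of depth less than $K$ in the $a$-th graph ball.

Centers belonging to different $W_a$ are more than $1$ apart. The corresponding Euclidean balls therefore intersect in a set of $\rho$-measure at most $\varphi d\,(0.9)^d$. By regularity there are only polynomially many such pairs, so the void probability is at most $e\prod_a\exp(-\rho|W_a|)$. The expected number is thus at most $e$ times the $m$-th power of the expected number of regular particles reaching $x$. The latter is at most $Cd$, by \eqref{subg} and \eqref{int}.

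It follows that such a tuple exists with probability at most $e(Cd)^m/m!\leq e^{-m}$. Outside this event $|\mathcal S|\leq(n_0+1)m$. Also, by \eqref{int},
\[\sum_i(-g(X_i,x))_+\leq d^{1.1}\]
except with probability $\exp(Cd-d^{1.1}/2)$.

These bounds hold simultaneously on a $d^{-2}$-net of $B(0,3)$, which has $e^{O(d\log d)}$ points. Let $x'\in B(0,3)$, and let $x$ be the nearest net point. Each nonzero term of $Q^*(x')$ comes from a particle reaching $x$, and is at most $C\sqrt d+(-g(X_i,x))_+$. So $Q^*(x')=O(d^{1.6})$ throughout $B(0,3)$, outside an event $\mathcal B$ of probability $o(1)$. Finally,
\[\varphi d\,\Pb^0(\text{(G2) fails})\leq\Eb\big[\one_{\mathcal B}\,\#\{i:|X_i|\leq1\}\big]=o(d).\]
This completes the proof of (1).

\textbf{Proof part 3: distant pairs.} By symmetry, the expectation in (2) is at most
\[\Eb^0\sum_{j:\,g_{0j}>H}(C_0+2Z_0(X_j)-g_{0j})_+.\]
Only gaps $g_{0j}\leq C\sqrt d$ contribute. So the exceptional event of Lemma \ref{lem.tree} contributes $o(1)$, by Cauchy--Schwarz. In the branching model, $\ub_0$ has a rotation invariant law and is independent of the distant children. Now \eqref{subg} and \eqref{int} give (2).

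\textbf{Proof part 4: crowding.} If $|z|\geq d^{0.95}$, then (3) follows from \eqref{crude}. By \eqref{crude} again, events of probability $e^{-cd}$ can be absorbed in $w_0$. So we may work in the branching model, with $|z|\leq d^{0.95}$. Then only the origin and its children contribute to $Q(z/d)$, and the origin contributes at most $Cd$.

For a distant child put $\tilde Z_i(x)=Z_i(x)$. For a child $i\sim0$ put $\tilde Z_i(x)=Z_i^\perp(x)+3y_{i0}^*$, where $Z_i^\perp$ is the reach of the part of $\ub_i$ orthogonal to $a_{i0}$. By \eqref{near}, for $|X_i-x|\leq2$,
\[Z_i(x)\leq\tilde Z_i(x)+C+3\epsilon_{i0},\]
where $\epsilon_{i0}=0$ for distant children. With a large constant $C_1$, define
\[\tilde Q(x)=\sum_{i\text{ child of }0}\one_{|X_i-x|\leq2}\big(C_1+\tilde Z_i(x)-g(X_i,x)\big)_+.\]

Condition on the positions of the children. The distant children carry independent curves with rotation invariant laws. For the others, integrate first over the rotations in $(\ast)$, and then over the $\gamma_{i0}^k$, which are independent by Lemma \ref{lem.cond}. In each step the factors are independent and obey \eqref{subg}. Averaging over the positions with \eqref{int}, we get for every fixed $x$
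\begin{equation}\label{mgf}
\log\Eb\, e^{\tilde Q(x)/2}\leq Cd\int e^g\,\Eb\big[e^{(C_1+Z-g)_+/2}-1\big]\dd g\leq Cd,
\end{equation}
where $Z$ is a fixed variable with Gaussian tail that dominates the reaches.

We pass to all $x$ by Gaussian smoothing, as in PAC-Bayesian bounds \cite{Cat}. Let $\omega\sim N(0,I_d)$. By \eqref{mgf} and Markov's inequality, $\Eb_\omega e^{\tilde Q(\omega/d)/2}\leq e^{Cd}$ except with probability $e^{-d}$. The relative entropy of $N(z,I_d)$ with respect to $N(0,I_d)$ is $|z|^2/2$. So the entropy inequality gives, simultaneously for all $z$,
\[\Eb_\omega\tilde Q((z+\omega)/d)\leq|z|^2+Cd.\]

Now fix a child which contributes to $Q(x)$, with $x=z/d$. With probability at least $\frac12$, we have $|\omega|\leq2\sqrt d$ and $|(X_i-x)\cdot\omega|\leq4$. On this event, moving $x$ by $\omega/d$ raises $g(X_i,x)$ by at most $6$, and lowers $Z_i(x)$ by at most $2\Lambda$. Summing over the children, we conclude for $C_1$ large that
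\[Q(z/d)\leq Cd+2\Eb_\omega\tilde Q((z+\omega)/d)+6\sum_{i\sim0}\epsilon_{i0}.\]
The last sum has mean $o(d)$, by \eqref{eps}. This proves (3).
\end{proof}

\section{Proof of the main estimate}\label{sec.energy}

Call a pair $\{i,j\}$ \textbf{foreseen} if both particles are good and $j\in\Oc_i$. This relation is symmetric and does not depend on time. Put $b_{ij}=x_i-x_j$, and split the force in \eqref{newton} as $F_i+G_i$, where $F_i$ comes from the foreseen pairs. Let $\bar F_i=-\sum V'(\bar h_{ij})\bar b_{ij}$, summed over the foreseen pairs. Sums over $i$ run over one period.

\begin{proof}[Proof of Proposition \ref{prop.main}] Part (1) was proved in Section \ref{sec.ansatz}. We divide the rest into 5 parts.

\textbf{Proof part 1: the residual.} By (G1), a particle has at most $Cd$ foreseen partners, and the matrix formed by the corresponding $\bar b_{ij}$ has norm at most $C$. In particular $|\bar F_i|\leq C\sqrt d$. Put $r_i=\ddot\ub_i-\bar F_i$ for good $i$, and $r_i=0$ for bad $i$. We claim that
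\begin{equation}\label{res}
\sup_t\Eb^0|r_0(t)|^2\leq C\tau^2d+o(d).
\end{equation}
If $j\sim0$ and $j\notin\Oc_0$, then $\bar h_{0j}>0$ by \eqref{gap}, so this bond exerts no force. The origin has $o_\Pb(d)$ bad neighbors, and they change the sum in Lemma \ref{lem.cons} by $o_\Pb(\sqrt d)$. Since $|r_0|\leq C\sqrt d$, that lemma gives $\Eb^0|r_0(t_k)|^2=o(d)$.

Within a layer, $\ddot\ub_0$ is constant, $\bar h_{0j}$ varies by at most $\tau(Z_{0j}+C)$, and $\bar b_{0j}$ varies by at most $C\tau/\sqrt d$. By (G1), $\bar F_0$ varies by at most $C\tau\sqrt d$. This proves \eqref{res}.

\textbf{Proof part 2: foreseen pairs.} Put $\delta_i=u_i-\ub_i$ and $\delta_{ij}=\delta_i-\delta_j$. Then
\[h_{ij}-\bar h_{ij}=\bar b_{ij}\cdot\delta_{ij}+|\delta_{ij}|^2/(2d).\]
Since $V'$ is bounded and Lipschitz,
\[|V'(h_{ij})-V'(\bar h_{ij})|\leq C\big(|\bar b_{ij}\cdot\delta_i|+|\bar b_{ij}\cdot\delta_j|+|\delta_{ij}|/\sqrt d\big).\]
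Now write
\[F_i-\bar F_i=-\sum_j\big(V'(h_{ij})-V'(\bar h_{ij})\big)\bar b_{ij}-\frac1d\sum_jV'(h_{ij})\delta_{ij}.\]
The matrix and degree bounds of Part 1, applied at both ends of each bond, give
\begin{equation}\label{lip}
\sum_i|F_i-\bar F_i|^2\leq C\sum_i|\delta_i|^2.
\end{equation}

\textbf{Proof part 3: the modulated energy.} Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi_i=\chi(|\delta_i|^2/d)$ for good $i$, and $\chi_i=0$ for bad $i$. Define $p_i=\dot u_i-\chi_i\dot\ub_i$ and
\[\Ec=\sum_i\Big(\frac12|p_i|^2+\chi_i\,\delta_i\cdot p_i+2|\delta_i|^2\Big)+\sum_{\{i,j\}\text{ unforeseen}}V(h_{ij}).\]
Then $\Ec\geq\sum_i(\frac14|p_i|^2+|\delta_i|^2)$. For good $i$, $\chi_i<1$ implies $|\delta_i|\geq\sqrt d$. Hence
\begin{equation}\label{deltadot}
|\dot\delta_i|\leq|p_i|+C|\delta_i|+C\sqrt d\,\one_{i\text{ bad}},\qquad|\dot\chi_i|\big(|\delta_i|+|\dot\ub_i|\big)\leq C|\dot\delta_i|.
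\end{equation}
Moreover,
\[\dot p_i=G_i+(F_i-\bar F_i)+(1-\chi_i)\bar F_i-\chi_ir_i-\dot\chi_i\dot\ub_i,\qquad|(1-\chi_i)\bar F_i|\leq C|\delta_i|,\]
because $\bar F_i=0$ for bad $i$. The time derivative of the last sum in $\Ec$ is $-\sum_iG_i\cdot\dot u_i$. Using \eqref{lip} and \eqref{deltadot}, we obtain
\begin{equation}\label{dE}
\dot\Ec\leq C\Ec+C\sum_i\big(|r_i|^2+d\,\one_{i\text{ bad}}\big)+\sum_i\chi_iG_i\cdot z_i,\qquad z_i:=\delta_i-\dot\ub_i.
\end{equation}

\textbf{Proof part 4: unforeseen pairs.} Label each pair so that $\chi_i\geq\chi_j$. Since $V'\leq0$, the last sum in \eqref{dE} equals
\begin{equation}\label{split}
\sum_{\{i,j\}\text{ unforeseen}}|V'(h_{ij})|\Big(\chi_j\,b_{ij}\cdot(z_i-z_j)+(\chi_i-\chi_j)\,b_{ij}\cdot z_i\Big).
\end{equation}
Only pairs with $h_{ij}<0$ contribute. Whenever $\chi_i>0$, we have $|u_i|\leq(\Lambda+2)\sqrt d$ and $|z_i|\leq(\Lambda+2)\sqrt d$.

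Suppose that $\chi_j>0$, so that both particles are good. With $u_{ij}=u_i-u_j$,
\[b_{ij}=a_{ij}+u_{ij}/d,\qquad a_{ij}\cdot u_{ij}=h_{ij}-g_{ij}-|u_{ij}|^2/(2d)\leq-g_{ij}.\]
Since $z_i=u_i-\ub_i-\dot\ub_i$, this gives
\[b_{ij}\cdot(z_i-z_j)\leq C_0+Z_{ij}-g_{ij}.\]
The pair is unforeseen, so the right side is negative unless $g_{ij}>H$.

Suppose next that $\chi_i>\chi_j$. Then $i$ is good and $\chi_j<1$. Expand around $X_i-x_j$ in place of $a_{ij}$:
\[b_{ij}=X_i-x_j+u_i/d,\qquad (X_i-x_j)\cdot u_i=h_{ij}-g(X_i,x_j)-|u_i|^2/(2d)\leq-g(X_i,x_j).\]
This gives
\[b_{ij}\cdot z_i\leq C_0+Z_i(x_j)-g(X_i,x_j).\]
The positive parts of these bounds, summed over $i$, are at most $Q(x_j)$.

Therefore \eqref{split} is at most
\[C\sum_{\{i,j\}:\,g_{ij}>H}(C_0+Z_{ij}-g_{ij})_++C\sum_{j:\,\chi_j<1}Q(x_j).\]
If $\chi_j<1$, then $j$ is bad or $|\delta_j|^2\geq d$. So Proposition \ref{prop.geom}(3) gives
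\[Q(x_j)\leq C|\delta_j|^2+Cd\,\one_{j\text{ bad}}+w_j.\]

\textbf{Proof part 5: conclusion.} Let $E(t)=(\rho L_d^d)^{-1}\Eb\,\Ec(t)$. Combining \eqref{dE}, \eqref{res}, Part 4 and Proposition \ref{prop.geom}, we get
\[\dot E\leq CE+Cd(\tau^2+e^{-H})+o(d).\]
At time zero, $\delta_i=0$ for all $i$, and $p_i=0$ for good $i$. An unforeseen pair with $g_{ij}<0$ contains a bad particle. By Cauchy--Schwarz,
\[E(0)\leq Cd\,\Pb^0(0\text{ is bad})^{1/2}=o(d).\]
Gronwall's inequality and \eqref{deltadot} prove part (2).

For part (3), only pairs with $g_{ij}\leq g_*$ matter. On average the origin belongs to $o(d)$ such pairs containing a bad particle, and the others are foreseen. For a foreseen pair, the identity at the start of Part 2 gives
\[\min\Big(1,\sup_t|h_{ij}-\bar h_{ij}|\Big)^2\leq C\int_0^T\Big(|a_{ij}\cdot\dot\delta_i|^2+|a_{ij}\cdot\dot\delta_j|^2+\frac{|\dot\delta_i|^2+|\dot\delta_j|^2}d\Big)\dd t.\]
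Sum this using (G1) and part (2). By Cauchy--Schwarz, replacing $h_{0j}$ by $\bar h_{0j}$ in $d^{-1}\sum_j\Psi(h_{0j})$ costs at most $C(\tau^2+e^{-H})^{1/2}+o(1)$ in $L^1$.

By Lemma \ref{lem.cons}, we may then replace $\bar h_{0j}$ by $\hf_{0j}$. By Lemmas \ref{lem.tree} and \ref{lem.cond}, the resulting average converges to $\av{\Psi(\hf)}$. These last two steps hold in $L^1$, because the degree of the origin divided by $d$ is bounded in $L^2$. This proves part (3), and completes the proof of Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AMZ} E. Agoritsas, T. Maimbourg and F. Zamponi. Out-of-equilibrium dynamical equations of infinite-dimensional particle systems I. The isotropic case. \emph{J. Phys. A} 52 (2019), 144002.
\bibitem{BM} M. Bayati and A. Montanari. The dynamics of message passing on dense graphs, with applications to compressed sensing. \emph{IEEE Trans. Inform. Theory} 57 (2011), 764--785.
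\bibitem{BDG} G. Ben Arous, A. Dembo and A. Guionnet. Cugliandolo--Kurchan equations for dynamics of spin-glasses. \emph{Probab. Theory Related Fields} 136 (2006), 619--660.
\bibitem{BG} G. Ben Arous and A. Guionnet. Large deviations for Langevin spin glass dynamics. \emph{Probab. Theory Related Fields} 102 (1995), 455--509.
\bibitem{BGSS} T. Bodineau, I. Gallagher, L. Saint-Raymond and S. Simonella. Derivation of the Boltzmann equation from hard-sphere dynamics (after Y. Deng, Z. Hani, and X. Ma). S\'eminaire Bourbaki, no. 1247, arXiv:2602.04407.
\bibitem{Bol} E. Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model. \emph{Comm. Math. Phys.} 325 (2014), 333--366.
\bibitem{Bre} Y. Brenier. Convergence of the Vlasov--Poisson system to the incompressible Euler equations. \emph{Comm. Partial Differential Equations} 25 (2000), 737--754.
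\bibitem{Cat} O. Catoni. \emph{PAC-Bayesian Supervised Classification}. IMS Lecture Notes 56, 2007.
\bibitem{CCM} M. Celentano, C. Cheng and A. Montanari. The high-dimensional asymptotics of first order methods with random data. arXiv:2112.07572.
\bibitem{Daf} C. M. Dafermos. The second law of thermodynamics and stability. \emph{Arch. Rational Mech. Anal.} 70 (1979), 167--179.
\bibitem{DHM} Y. Deng, Z. Hani and X. Ma. Long time derivation of the Boltzmann equation from hard sphere dynamics. arXiv:2408.07818.
\bibitem{DJW} Y. Deng, N. Jiang and Y. Wu. Long time derivation of the Boltzmann equation from dynamics of short-range potentials. arXiv:2611.20208.
\bibitem{GTMKZ} C. Gerbelot, E. Troiani, F. Mignacco, F. Krzakala and L. Zdeborov\'a. Rigorous dynamical mean-field theory for stochastic gradient descent methods. \emph{SIAM J. Math. Data Sci.} 6 (2024), 400--427.
\bibitem{Lan} O. E. Lanford. Time evolution of large classical systems. \emph{Lecture Notes in Physics} 38, Springer, 1975, 1--111.
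\bibitem{LP} G. Last and M. Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.
\bibitem{LBRS} C. Liu, G. Biroli, D. R. Reichman and G. Szamel. Dynamics of liquids in the large-dimensional limit. \emph{Phys. Rev. E} 104 (2021), 054606.
\bibitem{MKZ} T. Maimbourg, J. Kurchan and F. Zamponi. Solution of the dynamics of liquids in the large-dimensional limit. \emph{Phys. Rev. Lett.} 116 (2016), 015902.
\bibitem{MZ} A. Manacorda and F. Zamponi. Gradient descent dynamics and the jamming transition in infinite dimensions. \emph{J. Phys. A} 55 (2022), 334001.
\bibitem{OAI} OpenAI. The Boltzmann--Grad limit for stable radial potentials on regular kinetic intervals. Preprint, 2026, github.com/openai/math.
\bibitem{PUZ} G. Parisi, P. Urbani and F. Zamponi. \emph{Theory of Simple Glasses: Exact Solutions in Infinite Dimensions}. Cambridge University Press, 2020.
\bibitem{Sza} G. Szamel. Simple theory for the dynamics of mean-field-like models of glass-forming fluids. \emph{Phys. Rev. Lett.} 119 (2017), 155502.
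\end{thebibliography}
\end{document}
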